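\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\IR}{IR}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title{Induced Ramsey Numbers for Sparse Hypergraphs\\ and for a Fixed versus a Large Hypergraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $k$-uniform hypergraph $H$, let $\IR_q(H)$ be the least order of a $k$-uniform hypergraph in which every $q$-coloring of the edges yields a monochromatic induced copy of $H$. The red/blue version for two hypergraphs is denoted $\IR(S,T)$.

We prove that
$$\IR_q(H)\leq n^{40k^2\Delta}$$
if $H$ has maximum degree $\Delta$ and its order $n$ is large. This settles Trotter's conjecture in every uniformity. For $k\geq 3$, the general bound known before was exponential in a power of $n$. A polynomial bound also holds for bounded skeletal degeneracy. We further show that $\IR(S,T)\leq R(S,K_t^{(k)})^{C(S)}$ for every $T$ on $t$ vertices, which is the hypergraph form of the Kohayakawa--Pr\"omel--R\"odl conjecture.
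\end{abstract}

\section{Introduction}

A {\it $k$-graph} is a $k$-uniform hypergraph. The {\it induced Ramsey number} $\IR_q(H)$ of a $k$-graph $H$ is the least order of a $k$-graph $\Gamma$ such that every coloring of the edges of $\Gamma$ in $q$ colors produces an induced copy of $H$ in $\Gamma$ whose edges have one color. For $\IR(S,T)$ we use two colors and ask for a red induced $S$ or a blue induced $T$. These numbers are finite by a theorem of Abramson and Harrington \cite{AH} and of Ne\v{s}et\v{r}il and R\"odl \cite{NR}. The ordinary Ramsey numbers are denoted $R_q(H)$ and $R(S,T)$.

For graphs, induced Ramsey numbers are at most exponential, as shown by Arag\~ao, Campos, Dahia, Filipe, and Marciano \cite{ACDFM}. Two conjectures predicted that they are polynomial in natural situations. Trotter conjectured this for graphs of bounded degree, and \L uczak and R\"odl \cite{LR} proved it. Kohayakawa, Pr\"omel, and R\"odl \cite{KPR} conjectured it for a fixed graph versus an arbitrary one, and this was proved very recently \cite{ZKM,ACFK,Ne,Y}. To our knowledge, both problems have remained open for $k\geq 3$. In this note we solve them for all $k$.

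\begin{theorem}\label{degree}
Let $k,q\geq 2$ and $\Delta\geq 1$. If $n$ is sufficiently large, then every $k$-graph $H$ with at most $n$ vertices and maximum degree at most $\Delta$ satisfies
$$\IR_q(H)\leq n^{40k^2\Delta}.$$
Moreover, one host serves all such $H$, and in each coloring one color contains induced copies of all of them.
\end{theorem}

The exponent does not depend on $q$. For a host that serves all $H$, its linear dependence on $\Delta$ is best possible, see Lemma \ref{lower}.

The {\it skeleton} of $H$ is the graph on $V(H)$ that joins two vertices when they lie in a common edge. Its degeneracy is the {\it skeletal degeneracy} of $H$, a notion due to Fox, Sankar, Simkin, Zhou, and Zhou \cite{FSSZZ}. At the cost of a larger exponent, it can replace the maximum degree.

\begin{theorem}\label{degenerate}
Let $k,q\geq 2$ and $d\geq k-1$. If $n$ is sufficiently large, then every $k$-graph $H$ with at most $n$ vertices and skeletal degeneracy at most $d$ satisfies
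$$\IR_q(H)\leq n^{120k^2d\binom{d}{k-1}}.$$
\end{theorem}

For a fixed $k$-graph $S$, even the ordinary number $R(S,K_t^{(k)})$ can be exponential in $t$. The last theorem says that this is the only obstacle.

\begin{theorem}\label{offdiagonal}
For every $k$-graph $S$ with at least one edge there is a constant $C$ such that every $k$-graph $T$ on $t\geq k$ vertices satisfies
$$\IR(S,T)\leq R(S,K_t^{(k)})^{C}.$$
\end{theorem}

Our proofs resemble in outline the argument of Axenovich and Gorgol \cite{AG} for a star versus a fixed graph. In their random host the non-edges are spread so evenly that they can be handled as an additional color. The Regularity Lemma then reduces the problem to a non-induced one about cliques in a reduced graph, and an embedding lemma returns an induced copy. We also use a random host, a reduction to a non-induced problem, and an embedding step. Our hosts, however, have polynomially small density, and all errors must be polynomially small as well. So we replace the reduced graph by a weighted complete $k$-graph, a {\it dense model}. We also prove an embedding lemma in which a bounded number of auxiliary vertices, placed in the model, guide a random embedding of $H$ into the host.

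Section \ref{Known} collects earlier results and the simple lower bounds. The theorems are proved in Section \ref{Proofs}.

\section{Known results and general bounds}\label{Known}

\subsection{Sparse graphs, sparse hypergraphs, and the off-diagonal case}

For graphs of maximum degree $\Delta$, the exponent of \L uczak and R\"odl was lowered to $O(\Delta\log\Delta)$ for two colors by Fox and Sudakov \cite{FS}, whose proof also covers degenerate graphs. Conlon, Fox, and Zhao \cite{CFZ} lowered it to $2\Delta+8$. For graphs $S,T$ on $s\leq t$ vertices, Nenadov \cite{Ne} and Yang \cite{Y} proved $\IR(S,T)\leq \binom{s+t}{s}^{O(1)}$. Thus Theorems \ref{degree} and \ref{offdiagonal} are new only for $k\geq 3$.

Ordinary Ramsey numbers of $k$-graphs are linear when the degree is bounded \cite{CFS,CFKO}, and at most almost linear when the skeletal degeneracy is bounded \cite{FSSZZ}. For induced Ramsey numbers, the best general bound that we know of is due to Conlon, Dellamonica, La Fleur, R\"odl, and Schacht \cite{CDLRS}. It is a power of $R_q(H)$ whose exponent grows polynomially in the order of $H$. For bounded degree it gives $2^{n^{O(1)}}$, and it is also of at least this form in the setting of Theorem \ref{offdiagonal}. Special families were studied by Dellamonica, La Fleur, and R\"odl \cite{DLR}.

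The usual degeneracy of a hypergraph cannot be used in Theorem \ref{degenerate}. Conlon, Fox, and R\"odl \cite{CFR} found $1$-degenerate $3$-graphs $H$ on $n$ vertices with $R_4(H)\geq 2^{c\sqrt n}$. For the question of when $R(S,K_t^{(3)})$ is polynomial in $t$, see \cite{CFG}.

\subsection{General lower bounds}

Clearly $\IR(S,T)\geq R(S,T)$. Taking $T=K_t^{(k)}$ shows that Theorem \ref{offdiagonal} is sharp up to the value of $C$. The next lemma is a standard count. It concerns a common host and gives no bound for an individual $H$.

\begin{lemma}\label{lower}
For $k\geq 2$ and $\Delta\geq 1$ there is $c>0$ such that the following holds for all $n\geq k$. If $\Gamma$ contains an induced copy of every $k$-graph with at most $n$ vertices and maximum degree at most $\Delta$, then $|V(\Gamma)|\geq cn^{(k-1)\Delta/k}$.
\end{lemma}

\begin{proof}
Fix $k$ disjoint sets of size $m=\lfloor n/k\rfloor$. There are $(m!)^{(k-1)\Delta}$ sequences of $\Delta$ perfect matchings whose edges meet each set once. The union of such a sequence has maximum degree at most $\Delta$. A given union arises at most $\Delta^{\Delta m}$ times, because in each matching each vertex of the first set has at most $\Delta$ possible edges. A labeled induced copy is determined by the images of its $km$ vertices. Hence $|V(\Gamma)|^{km}\geq (m!)^{(k-1)\Delta}\Delta^{-\Delta m}$, and we use $m!\geq (m/e)^m$.
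\end{proof}

\section{Proofs of the main results}\label{Proofs}

Throughout, $V$ is the vertex set of the host and $N=|V|$. Averages over $V^k$, or over maps into $V$, are uniform unless we say otherwise. We view a $k$-graph $G$ on $V$ as a symmetric function $1_G:V^k\to\{0,1\}$, which vanishes on tuples with a repeated entry. For a symmetric function $f$ on $V^k$ and a $k$-graph $F$, let
$$\hom(F,f)=\E_{\phi:V(F)\to V}\prod_{e\in E(F)}f(\phi(e)).$$
A {\it cut function} is a product $u=u_1\cdots u_k$, where $u_i:V^k\to\{0,1\}$ does not depend on the $i$th coordinate. There are at most $2^{kN^{k-1}}$ of them. The {\it cut norm} is $\|f\|=\max_u|\E fu|$. By linearity in each $u_i$, the maximum is unchanged if the $u_i$ may take values in $[0,1]$.

\subsection{Proof of Theorem \ref{degree}}

The first three lemmas construct the host and compare it with its model. They will be used again for Theorem \ref{offdiagonal}. The first is a dense model theorem for a random sample. Its proof uses the minimax argument of Gowers \cite{Go} and of Reingold, Trevisan, Tulsiani, and Vadhan \cite{RTTV}. For dense models in random sets, see Conlon and Gowers \cite{CG}.

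\begin{lemma}\label{model}
There is an absolute constant $C_0$ with the following property. Let $\Omega$ and $\cA$ be finite non-empty sets, and let $\Psi=-\Psi$ be a finite set of at least two functions $\Omega\times\cA\to[-1,1]$. Let $0<\eta<1$ and $L\geq C_0\eta^{-4}\ln(2|\cA|)\ln|\Psi|$. Choose $B_1,\ldots,B_L\in\Omega$ independently and uniformly.

With probability at least $3/4$, for all $a_1,\ldots,a_L\in\cA$ there is a random pair $(B,a)\in\Omega\times\cA$, with $B$ uniform, such that
$$\Big|\frac1L\sum_{l=1}^L\psi(B_l,a_l)-\E\psi(B,a)\Big|\leq\eta\qquad\text{for all }\psi\in\Psi.$$
\end{lemma}

\begin{proof}
Write $\psi^*(B)=\max_a\psi(B,a)$. Let $M=\lceil 32\eta^{-2}\ln(2|\cA|)\rceil$, and let $\Psi'$ be the set of averages of $M$ members of $\Psi$, with repetitions allowed. By Hoeffding's inequality, with probability at least $1-|\Psi|^Me^{-L\eta^2/8}\geq 3/4$ we have
\begin{equation}\label{sample}
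\frac1L\sum_l\psi^*(B_l)\leq \E\psi^*(B)+\frac\eta2\qquad\text{for all }\psi\in\Psi'.
\end{equation}
Fix a sample with this property.

Let $\psi$ be a convex combination of members of $\Psi$. Draw $M$ members independently according to its coefficients, and let $\psi'$ be their average. For each fixed $B$, the maximal inequality for sub-Gaussian variables bounds the expectation of $\max_a|\psi'(B,a)-\psi(B,a)|$ by $\sqrt{2\ln(2|\cA|)/M}\leq\eta/4$. So for some choice of $\psi'$,
$$\frac1L\sum_l|(\psi')^*(B_l)-\psi^*(B_l)|+\E_B|(\psi')^*(B)-\psi^*(B)|\leq\frac\eta2 .$$
Together with (\ref{sample}), this shows that for all $a_1,\ldots,a_L$,
$$\frac1L\sum_l\psi(B_l,a_l)\leq\frac1L\sum_l\psi^*(B_l)\leq\E\psi^*(B)+\eta.$$
Thus for each $\psi$ in the convex hull of $\Psi$ there is a pair $(B,a)$, with $B$ uniform, for which $\frac1L\sum_l\psi(B_l,a_l)-\E\psi(B,a)\leq\eta$. Indeed, let $a$ maximize $\psi(B,\cdot)$. The distributions of such pairs form a polytope, and the left side is affine both in the distribution and in $\psi$. By the minimax theorem, one distribution works for all $\psi$. Since $\Psi=-\Psi$, the lemma follows.
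\end{proof}

Our host is a sparse random union of copies of a $k$-graph $J$. For Theorems \ref{degree} and \ref{degenerate}, $J$ is a single edge. To describe the model, consider a random pair $(B,a)$, where $B:V(J)\to V$ is a uniform map and $a:E(J)\to\{0,1,\ldots,q\}$. Independently, take a uniform edge $e$ of $J$ with its vertices in a uniform order. Then $B(e)$ is uniform in $V^k$, and we set
\begin{equation}\label{defW}
W_i(x)=\Pr\big[a(e)=i\ \big|\ B(e)=x\big],\qquad i=0,\ldots,q.
\end{equation}
These functions are symmetric and non-negative, and their sum is $1$.

\begin{lemma}\label{host}
For $k,q\geq 2$ there is $C_1$ with the following property. Let $J$ be a $k$-graph with $j$ vertices and $m\geq 1$ edges, and let $\cA$ be a set of colorings $E(J)\to\{1,\ldots,q\}$. Let $0<\eta\leq p<1$ and $N\geq C_1m^2/(p\eta^4)$. Then there is a $k$-graph $\Gamma$ on $N$ vertices, which is an edge-disjoint union of induced copies of $J$ called blocks, such that the following holds.

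Suppose that $\Gamma$ has color classes $G_1,\ldots,G_q$ and that each block is colored by a member of $\cA$. Put $g_i=1_{G_i}/p$. Then there is a random pair $(B,a)$, with $B$ uniform and $a\in\cA\cup\{0\}$, whose functions (\ref{defW}) satisfy
$$\E W_0=\Pr[a=0]\leq 2pj^{2k}\qquad\text{and}\qquad\sum_{i=1}^q\|g_i-W_i\|\leq\eta.$$
Here $0$ denotes the coloring that is identically zero.
\end{lemma}

\begin{proof}
Let $L=\lfloor pN^k/(k!\,m)\rfloor$, and choose independent uniform maps $B_1,\ldots,B_L$ from $V(J)$ to $V$. Call $B_l$ {\it clean} if it is injective and no other $B_{l'}$ has $k$ of its vertices in its image. The probability that $B_l$ is not clean is at most
$$\frac{j^2}N+L\binom jk\frac{j^k}{N^k}\leq\frac{pj^{2k}}2.$$
So with probability at least $1/2$, at most $pj^{2k}L$ maps are not clean. Let $\Gamma$ be the union of the copies $B_l(J)$ with $B_l$ clean. These copies are induced and edge-disjoint.

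For $0\leq i\leq q$ and a cut function $u$, let
$$\psi_{i,u}(B,a)=\E_e\big[1(a(e)=i)\,u(B(e))\big],$$
with $e$ as in (\ref{defW}). We apply Lemma \ref{model} to these functions and their negatives, with the set $\cA\cup\{0\}$ and the error $\eta'=\eta/(2q)$. It requires $L\geq C'\eta^{-4}mN^{k-1}$ for some $C'=C'(k,q)$, which holds if $C_1$ is large. We may also assume $L\geq 1/\eta'$. Fix maps that satisfy both its conclusion and the above bound on the number of maps that are not clean.

Given a coloring of $\Gamma$, let $a_l$ be the coloring of the block $B_l(J)$ if $B_l$ is clean, and let $a_l=0$ otherwise. Take $(B,a)$ from Lemma \ref{model}. Then $\E\psi_{i,u}(B,a)=\E W_iu$. For $i\geq1$ we have
$$\E g_iu=\frac{k!\,mL}{pN^k}\cdot\frac1L\sum_l\psi_{i,u}(B_l,a_l),$$
and the first factor lies between $1-1/L$ and $1$. Hence $\|g_i-W_i\|\leq 2\eta'=\eta/q$. Finally, the function $\psi_{0,1}$ gives $\Pr[a=0]\leq pj^{2k}+\eta'\leq 2pj^{2k}$.
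\end{proof}

In the situation of Lemma \ref{host}, write
$$\nu=g_1+\cdots+g_q=1_\Gamma/p,\qquad W_*=W_1+\cdots+W_q.$$
Then $0\leq W_*\leq 1$ and $\|\nu-W_*\|\leq\eta$. Call a symmetric function $f$ {\it admissible} if $0\leq f\leq\nu$ or $0\leq f\leq 1$. The point of the next lemma is that the power of $p$ in the error depends on the maximum degree of $F$ and not on its size.

\begin{lemma}\label{counting}
Let $F$ be a $k$-graph with maximum degree at most $\Lambda$. Put $\delta=2\eta p^{-k\Lambda}$, and assume $|E(F)|\delta\leq1$.

{\rm(a)} We have $\hom(F,\nu)\leq 2$.

{\rm(b)} Consider the average
$$\E_{\phi:V(F)\to V}\ U(\phi)\prod_{e\in E(F)}f_e(\phi(e)),$$
where each $f_e$ is admissible and $U$ is a product of $[0,1]$-valued functions, each depending on the images of at most $k-1$ vertices. If one $f_e$ is replaced by an admissible $f'_e$ with $\|f_e-f'_e\|\leq\eta$, then the average changes by at most $\delta$.
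\end{lemma}

\begin{proof}
We prove (b) and the bound $\hom(F,\nu)\leq 1+|E(F)|\delta$ together, by induction on $|E(F)|$. Both are trivial if $F$ has no edges.

For (b), fix the images of the vertices outside $e$. At most $k\Lambda$ other edges meet $e$. The factor of each is at most $1/p$ and is independent of the image of some vertex of $e$. Each factor of $U$ is also independent of the image of some vertex of $e$. So the product of all these factors equals $p^{-k\Lambda}u_1\cdots u_k$, where $u_i$ has values in $[0,1]$ and does not depend on the $i$th vertex of $e$. Its average against $f_e-f'_e$ has absolute value at most $\eta p^{-k\Lambda}$. The remaining factors belong to edges disjoint from $e$. The average of their product is at most $\hom(F',\nu)$ for a proper subgraph $F'$ of $F$, which is at most $2$ by induction. This proves (b).

Now replace $\nu$ by $W_*\leq1$ on one edge $e$. By (b), $\hom(F,\nu)\leq\hom(F-e,\nu)+\delta$, which completes the induction.
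\end{proof}

We turn to the embedding. When $V(H)$ is ordered, the {\it parents} of a vertex are its earlier neighbors in the skeleton. We call $H$ {\it $(s,\lambda)$-local} if it has an order with the following property. For every vertex $x$ and every set $\tau$ of at most $k-1$ earlier vertices, there is a set $A$ of at most $s$ vertices, all earlier than $x$, such that

\begin{enumerate}
\item $A$ contains $\tau$ and all parents of $x$,
\item $H[A\cup\{x\}]$ has maximum degree at most $\lambda$, and
\item at most $\lambda$ edges have their last vertex in $A$ and are not contained in $A$.
\end{enumerate}

The auxiliary vertices in the next proof are a form of dependent random choice. Multipartite versions of that method were used for ordinary Ramsey numbers in \cite{CFS,Lee,FSSZZ}. Here these vertices are joined to the copy of $H$ only in the model, so their number does not affect the exponent.

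\begin{lemma}\label{embedding}
Let $k,q\geq 2$, $s\geq k$, and $\lambda\geq 1$, and let $n$ be sufficiently large. There is a $k$-graph $\Gamma$ on at most $n^{40k^2\lambda}$ vertices such that, in every $q$-coloring of its edges, some color contains an induced copy of every $(s,\lambda)$-local $k$-graph on at most $n$ vertices.
\end{lemma}

\begin{proof}
Implicit constants in this proof depend only on $k,q,s,\lambda$. Let
$$p=n^{-k-1},\qquad \eta=p^{6k\lambda},\qquad \beta=n^{-1/(s+2)},\qquad r=(s+2)\big((k+1)\lambda+3\big).$$
Note that $\beta^{-s-2}=n$ and $\beta^r=p^\lambda n^{-3}$. Take $\Gamma$ from Lemma \ref{host}, where $J$ is a single edge, $\cA$ consists of its $q$ colorings, and $N=\lceil C_1/(p\eta^4)\rceil$. Since $(k+1)(24k\lambda+1)<40k^2\lambda$, we have $N\leq n^{40k^2\lambda}$.

Fix a coloring of $\Gamma$ and the corresponding functions $W_0,\ldots,W_q$. Lemma \ref{counting} applies, with $\Lambda=4\lambda$ and $\delta=2p^{2k\lambda}$, to every $F$ with at most $s+2$ vertices and maximum degree at most $4\lambda$.

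\medskip
\noindent{\bf The color.}
Let $K$ be the $k$-graph with parts $Y_1,\ldots,Y_{s+1}$, each of size $r$, whose edges are all $k$-sets with at most one vertex in each part. Let $R=R_q(K)$, which is a constant. Choose $x_1,\ldots,x_R\in V$ independently and uniformly. Give each $k$-set of indices a color from $\{0,\ldots,q\}$, independently, with the probabilities given by $W_0,\ldots,W_q$ at the corresponding tuple. Color $0$ appears with probability at most $R^k\E W_0=O(p)$. If it does not appear, there is a monochromatic copy of $K$. Therefore
$$\sum_{i=1}^qR^{|V(K)|}\hom(K,W_i)\geq\frac12 .$$
Fix $i\geq1$ that maximizes $\hom(K,W_i)$. Write $W=W_i$, $g=g_i$, and $Z=\hom(K,W)$, so that $1/Z=O(1)$. This choice does not depend on $H$.

\medskip
\noindent{\bf The random embedding.}
Let $H$ be $(s,\lambda)$-local, with at most $n$ vertices. Each vertex has at most $s$ parents, so the skeleton has a proper coloring $c:V(H)\to\{1,\ldots,s+1\}$. A {\it face} is a subset of $V(H)$ that lies in an edge or has at most one element. For a face $\sigma$, let $\cE(\sigma)$ be the family of $k$-sets $\sigma\cup Y$, where $Y\subseteq V(K)$ has at most one vertex in each part and avoids $Y_{c(v)}$ for all $v\in\sigma$. Thus $\cE(\emptyset)=E(K)$, and $\cE(\sigma)=\{\sigma\}$ when $\sigma$ is an edge. For a map $\phi$ from $V(K)\cup\sigma$ to $V$, put
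$$w(\sigma)=\prod_{e\in\cE(\sigma)}W(\phi(e)),\qquad
w'(\sigma)=\begin{cases}g(\phi(\sigma))&\text{if }|\sigma|=k,\\ w(\sigma)&\text{if }|\sigma|<k.\end{cases}$$

We build a random map $\phi$ on $V(K)\cup V(H)$. First choose $\phi$ on $V(K)$ with probability proportional to $w(\emptyset)$. Then consider the vertices of $H$ in order. On reaching $x$, define for $z\in V$
$$f_x(z)=\prod_\sigma w'(\sigma),\qquad \tilde f_x(z)=\prod_\sigma w(\sigma),$$
where $\sigma$ runs over the faces with last vertex $x$ and we substitute $\phi(x)=z$. Let $\mu_x=\E_zf_x(z)$ and $\tilde\mu_x=\E_z\tilde f_x(z)$. If $\mu_x<\beta$, the process stops. Otherwise we choose $\phi(x)=z$ with probability $f_x(z)/(N\mu_x)$. At most $\lambda$ edges have last vertex $x$, so $f_x\leq p^{-\lambda}$.

Call $\tau$ a {\it gap at $x$} if it consists of $k-1$ vertices earlier than $x$ and $\tau\cup\{x\}\notin E(H)$. For such $\tau$, let
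$$\mu_{x,\tau}=\E_zf_x(z)\,\nu(\phi(\tau),z),\qquad \tilde\mu_{x,\tau}=\E_zf_x(z)\,W_*(\phi(\tau),z)\leq\mu_x.$$
We shall bound the probability that the process reaches $x$ and one of the following events occurs:
$$\text{(i) }\tilde\mu_x<2\beta,\qquad\text{(ii) }|\mu_x-\tilde\mu_x|>\beta,\qquad\text{(iii) }|\mu_{x,\tau}-\tilde\mu_{x,\tau}|>\beta.$$

\medskip
\noindent{\bf The distribution of a few images.}
Take the set $A$ that locality provides for $x$ and $\tau$. For (i) and (ii) we use $\tau=\emptyset$. Each event depends only on the restriction of $\phi$ to $V(K)\cup A$. We claim that every non-negative function $\xi$ of this restriction satisfies
\begin{equation}\label{domination}
\E\big[\xi\cdot1(\text{$x$ is reached})\big]\leq\frac{\beta^{-s}p^{-\lambda}}Z\ \E_0\Big[\xi\prod_{\substack{\sigma\subseteq A\\|\sigma|<k}}w(\sigma)\prod_{e\in E(H[A])}\nu(\phi(e))\Big].
\end{equation}
Here $\sigma$ runs over faces, including $\emptyset$, and $\E_0$ is the uniform average over maps $V(K)\cup A\to V$.

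Indeed, fix such a map. Its restriction to $V(K)$ is chosen with probability $N^{-|V(K)|}w(\emptyset)/Z$. Given any history that agrees with it so far, a vertex $v\in A$ receives its prescribed image $z$ with probability at most $f_v(z)/(\beta N)$. In $f_v(z)$, bound $g$ by $\nu$ on edges inside $A$, bound $g$ by $1/p$ on the other edges, and bound $w(\sigma)$ by $1$ on the smaller faces not contained in $A$. The result depends only on the fixed map. By condition 3, the bound $1/p$ is used at most $\lambda$ times in total. Multiplying over $v\in A$ gives (\ref{domination}).

\medskip
\noindent{\bf Event (i).}
Let $y\in Y_{c(x)}$, let $\sigma$ be a face with last vertex $x$, and let $e\in\cE(\sigma)$. Then $\sigma-x$ is a face contained in $A$, it has fewer than $k$ elements, and $e-x+y\in\cE(\sigma-x)$. Different pairs $(y,e)$ give different sets $e-x+y$. Since $W\leq1$, we obtain
$$\prod_{\sigma\subseteq A,\ |\sigma|<k}w(\sigma)\leq\prod_{y\in Y_{c(x)}}\tilde f_x(\phi(y)).$$
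The function $\tilde f_x$ does not depend on the images of $Y_{c(x)}$. So averaging the right side over these $r$ images gives $\tilde\mu_x^{\,r}$, which is less than $(2\beta)^r$ on event (i). By (\ref{domination}) and Lemma \ref{counting}(a), the probability of (i) is at most
$$\frac{\beta^{-s}p^{-\lambda}}Z\,(2\beta)^r\hom(H[A],\nu)=O(n^{-2}).$$

\medskip
\noindent{\bf Events (ii) and (iii).}
Fix $\phi$ on $V(K)$. Let $F$ be obtained from $H[A\cup\{x\}]$ by replacing $x$ with two copies $x',x''$, each with the same link as $x$. It has maximum degree at most $2\lambda$. Multiply each of $\mu_x^2$, $\mu_x\tilde\mu_x$, and $\tilde\mu_x^2$ by $\prod_{e\in E(H[A])}\nu(\phi(e))$, and average over maps $A\to V$. We obtain three averages for $F$ of the kind in Lemma \ref{counting}(b), with the factors $w(\sigma)$, $|\sigma|<k$, forming $U$. The first becomes the third after at most $2\lambda$ replacements of $g$ by $W$, and the second does so after at most $\lambda$. Hence
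$$\E_0\Big[(\mu_x-\tilde\mu_x)^2\prod_{e\in E(H[A])}\nu(\phi(e))\Big]\leq4\lambda\delta.$$

For (iii), add the sets $\tau\cup\{x'\}$ and $\tau\cup\{x''\}$ to $F$ as edges. They are new edges because $\tau$ is a gap, and the maximum degree is now at most $2\lambda+2\leq4\lambda$. Replacing $\nu$ by $W_*$ on these two edges gives, in the same way,
$$\E_0\Big[(\mu_{x,\tau}-\tilde\mu_{x,\tau})^2\prod_{e\in E(H[A])}\nu(\phi(e))\Big]\leq4\delta.$$
Apply (\ref{domination}) with $\xi$ equal to the relevant square divided by $\beta^2$, and use $w(\sigma)\leq1$. Each of (ii) and (iii) has probability at most
$$\frac{\beta^{-s-2}p^{-\lambda}}Z\cdot4\lambda\delta=O\big(np^{(2k-1)\lambda}\big)=O(n^{-k-1}).$$

\medskip
\noindent{\bf Conclusion.}
There are at most $n$ vertices and at most $n^k$ pairs $(x,\tau)$. So with probability $1-O(1/n)$, none of the events occurs at any vertex that is reached. Then $\mu_x\geq\beta$ at every step, and the process finishes.

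Suppose that the process does not stop at $x$ and that (iii) does not occur for a gap $\tau$. Then $\mu_{x,\tau}\leq\mu_x+\beta\leq2\mu_x$. So the conditional probability that $\phi(\tau\cup\{x\})$ is an edge of $\Gamma$ equals $p\mu_{x,\tau}/\mu_x\leq2p$. Summed over all non-edges of $H$, this contributes at most $2pn^k=O(1/n)$. Finally, two vertices of $H$ receive the same image with probability at most $n^2p^{-\lambda}/(\beta N)=o(1)$.

Thus, with positive probability, $\phi$ is defined and injective on $V(H)$ and sends no non-edge to an edge of $\Gamma$. Every edge $e$ of $H$ has $g(\phi(e))>0$ by construction. So $\phi$ gives an induced copy of $H$ in color $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degree}]
The skeleton of $H$ has maximum degree less than $k\Delta$. Color it properly with the numbers $1,\ldots,k\Delta$, and order the vertices by increasing color. A parent always has a smaller color than its child. So starting from one vertex and repeatedly passing to parents, we meet at most $(k\Delta)^{k\Delta}$ vertices.

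Given $x$ and $\tau$, let $A$ be the smallest set that contains $\tau$ and the parents of $x$ and is closed under taking parents. Its vertices are earlier than $x$, and $|A|\leq s=k(k\Delta)^{k\Delta}$. Every edge with its last vertex in $A$ is contained in $A$. Hence $H$ is $(s,\Delta)$-local, and Lemma \ref{embedding} applies.
\end{proof}

\subsection{Proof of Theorem \ref{degenerate}}

\begin{proof}[Proof of Theorem \ref{degenerate}]
Order $V(H)$ so that each vertex has at most $d$ parents. Then each vertex is the last vertex of at most $\binom d{k-1}$ edges. Given $x$ and $\tau$, let $A$ consist of $\tau$ and the parents of $x$. We have $|A|\leq d+k-1\leq2d$. So at most $\lambda=3d\binom d{k-1}$ edges have their last vertex in $A\cup\{x\}$, which gives conditions 2 and 3. Hence $H$ is $(2d,\lambda)$-local, and Lemma \ref{embedding} applies.
\end{proof}

\subsection{Proof of Theorem \ref{offdiagonal}}

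Let $T[b]$ be the blow-up of $T$ in which each vertex is replaced by $b$ clones. A {\it transversal} consists of one clone of each vertex, and it induces a copy of $T$. Planting random blow-ups of $T$ in the host is an idea of Kohayakawa, Pr\"omel, and R\"odl \cite{KPR}. We need the following second moment estimate.

\begin{lemma}\label{transversal}
Let $S$ and $T$ be $k$-graphs on $s$ and $t\geq k$ vertices, let $R=R(S,K_t^{(k)})$, and let $b=4tR$. Let $X\subseteq V^k$ be symmetric, with $\hom(S,1_X)<R^{-s}/2$. If $B:V(T[b])\to V$ is a uniform map, then with probability at least $1/2$ there is a transversal none of whose edges is mapped into $X$.
\end{lemma}

\begin{proof}
Choose $x_1,\ldots,x_R\in V$ independently and uniformly. Color a $k$-set of indices red if its tuple lies in $X$, and blue otherwise. The expected number of red copies of $S$ is less than $1/2$. So with probability at least $1/2$ there is a blue $K_t^{(k)}$. Condition on this event, choose one such clique, and label its vertices by $V(T)$. This gives a random map $V(T)\to V$ that sends no edge into $X$.

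Let $\rho$ be the density of this map with respect to the uniform distribution, and let $\rho_I$ be the density of its restriction to $I\subseteq V(T)$. The values on $I$ occur among $x_1,\ldots,x_R$ at distinct indices. Hence $\rho_I\leq 2R^{|I|}\leq(2R)^{|I|}$ for $I\neq\emptyset$, while $\rho_\emptyset=1$.

View a transversal as a map $\pi:V(T)\to V(T[b])$, and let $Y$ be the average of $\rho(B\circ\pi)$ over all transversals. Then $\E Y=1$. If $\pi$ and $\pi'$ agree exactly on $I$, then
$$\E\big[\rho(B\circ\pi)\rho(B\circ\pi')\big]=\E\rho_I^2\leq(2R)^{|I|}.$$
At most a $b^{-|I|}$ fraction of the pairs agree exactly on $I$. Therefore $\E Y^2\leq(1+2R/b)^t<2$, and $\Pr[Y>0]\geq1/2$ by the Cauchy--Schwarz inequality. If $Y>0$, then some $B\circ\pi$ lies in the support of $\rho$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{offdiagonal}]
Let $s=|V(S)|$ and $R=R(S,K_t^{(k)})$. Since $S$ has an edge, $R\geq t\geq2$. If $T$ has no edges, then $\IR(S,T)\leq t$, so assume that it has one.

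Let $J=T[4tR]$. It has $j\leq4R^3$ vertices and $m\leq j^k$ edges. Put
$$\gamma=\tfrac12(8m)^{-s^k}R^{-s},\qquad p=\frac{\gamma}{16s^kj^{2k}},\qquad\eta=p^{ks^k+1},\qquad N=\Big\lceil\frac{C_1m^2}{p\eta^4}\Big\rceil,$$
where $C_1$ is the constant of Lemma \ref{host} for $q=2$, and we may assume $C_1\geq1$. Then $N\leq R^C$ for a constant $C$ depending only on $k$ and $s$. Let $\cA$ be the set of red/blue colorings of $J$ in which every transversal has a red edge, and take $\Gamma$ from Lemma \ref{host}.

Consider a coloring of $\Gamma$ with no blue induced $T$. The blocks are induced, so each is colored by a member of $\cA$. Let $(B,a)$ be the random pair from Lemma \ref{host}, and let $g$ and $W$ be the functions that belong to red. Note that $\Pr[a=0]\leq 2pj^{2k}\leq1/8$.

We claim that $\hom(S,W)\geq\gamma$. Let $X$ be the set of tuples with $W\geq1/(8m)$. If the claim fails, then $\hom(S,1_X)<R^{-s}/2$. By Lemma \ref{transversal}, with probability at least $1/2-1/8$ we have $a\in\cA$ and some transversal has no edge mapped into $X$ by $B$. In that case there is an edge $e$ of $J$ such that $a(e)$ is red and $B(e)\notin X$. But by (\ref{defW}), the expected number of such edges is
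$$m\,\E\big[W(1-1_X)\big]\leq\frac18.$$
This contradiction proves the claim.

Lemma \ref{counting} applies to every $k$-graph on $V(S)$, with $\Lambda=s^k$ and $\delta=2p$. Replacing $W$ by $g$ one edge at a time gives
$$\hom(S,g)\geq\gamma-2ps^k\geq\frac{7\gamma}8 .$$
The maps that send some non-edge $e$ of $S$ to an edge of $\Gamma$ contribute to this average at most
$$\sum_e p\hom(S+e,\nu)\leq2ps^k\leq\frac\gamma8 .$$
The maps that are not injective contribute at most $s^2p^{-s^k}/N\leq s^2p\leq\gamma/8$. So some injective map sends every edge of $S$ to a red edge and every non-edge of $S$ to a non-edge of $\Gamma$. Its image is a red induced copy of $S$.
\end{proof}

\end{document}
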